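\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\usepackage[round]{natbib}

\newcommand{\ball}{\operatorname{ball}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\origin}{\mathbf{o}}
\newcommand{\Reals}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Dom}{\mathcal{F}}
\newcommand{\Mart}{\mathfrak{M}}
\newcommand{\Net}{\mathcal{S}}
\newcommand{\grad}{\nabla_{\!\Pi}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Brownian Motion on the Poisson Line Metric Space}
\author{Claude}
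\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The improper Poisson line process of Aldous and Kendall, marked by speeds with exponent \(\gamma>2\), turns the plane into a random metric space. Kendall asked for a counterpart of Liouville Brownian motion on this space. We construct such processes as scaling limits. Run Brownian motion, in the travel-time metric, on the roads faster than a threshold, and weight the roads at each crossing by the \(\kappa\)-th power of their speeds. For all \(\gamma>2\) and \(\kappa\geq0\), almost surely and from every starting point, this process converges after a linear change of time as the threshold tends to zero. There are four phases, whose boundaries are found exactly. The limit may be ordinary Brownian motion; or a singular diffusion of Liouville type, which moves only on the roads but spends no time there, and whose spectral dimension we compute; or a process which leaves the roads by instantaneous flights; or a diffusion which satisfies Varadhan's formula for the travel-time metric. In dimensions three and higher the corresponding singular diffusions never change road.
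\end{abstract}

\begin{quotation}\noindent
\textsc{Dirichlet form}; \textsc{Liouville Brownian motion}; \textsc{Poisson line process}; \textsc{quenched scaling limit}; \textsc{saddle surface}; \textsc{SIRSN}; \textsc{spectral dimension}; \textsc{Varadhan's formula}; \textsc{Walsh Brownian motion}
\end{quotation}

\section{Introduction}\label{sec:intro}

Let \(\Pi\) be a Poisson process of lines \(\ell\) in the plane, marked by speeds \(v>0\), with intensity \((\gamma-1)v^{-\gamma}\dd v\,\mu_2(\mathrm{d}\ell)\). Here \(\mu_2\) is invariant line measure and \(\gamma>2\). We call the marked lines \emph{roads}. \citet{Aldous} suggested that fastest routes along these roads should form a scale-invariant random spatial network (SIRSN), and \citet{Kendall17} proved that least travel time \(T\) is a geodesic metric. Several of the questions which close the latter paper have been answered. \citet{Kahn} established the SIRSN property in every dimension, and \citet{BCK} proved that planar geodesics do not pause \emph{en route}. The Hausdorff dimension of the space was found by \citet{Blanc}.

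Kendall's final question concerned diffusion. He proposed using Dirichlet forms to build processes which would be to this space what Liouville Brownian motion \citep{Berestycki,GRV} is to the Brownian map. \citet{Kendall20} later constructed piecewise-linear random flights on \(\Pi\). He mentioned Walsh Brownian motion \citep{BPY} as an alternative, but set it aside because its relation to the speeds is only indirect. To our knowledge no diffusion has been constructed from \(\Pi\). We construct a family of them, starting from the following approximations.

\begin{defn}[Network Brownian motion]\label{def:W}
Fix \(\kappa\geq0\). The \emph{scale} of a road of speed \(v\) is \(\rho=v^{\gamma-1}\), and \(\Net^\eps\) is the union of the roads of scale at least \(\eps\). The \emph{network Brownian motion} \(W^\eps\) is the Walsh Brownian motion on \(\Net^\eps\) for which, when roads are parametrized by travel time,
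\begin{enumerate}
\item the motion between crossings is standard Brownian motion;
\item each excursion from a crossing chooses one of the four half-roads with probability proportional to \(v^\kappa\).
\end{enumerate}
\end{defn}

We show that \(W^\eps\) converges as \(\eps\to0\), after a deterministic linear change of time, to a process \(Y\) which does not explode. This holds for almost every \(\Pi\), simultaneously for all starting points. The limit is scale-equivariant, with time scaling as the \(\theta\)-th power of Euclidean distance, and it has four phases.
\begin{center}\small
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{clll}
Phase & Range of \(\kappa\) & \(\theta\) & Nature of \(Y\)\\ \hline
I & \(\kappa\leq\gamma-2\) & \(2\) & planar Brownian motion\\
II & \(\gamma-2<\kappa\leq\min\{\gamma,2\gamma-3\}\) & \(3-\frac{\kappa+1}{\gamma-1}\) & singular diffusion, reversible for area\\
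III & \(2\gamma-3<\kappa\leq\gamma\) & \(3-\frac{\kappa+1}{\gamma-1}\) & instantaneous flights\\
IV & \(\kappa>\gamma\) & \(2\,\frac{\gamma-2}{\gamma-1}\) & Brownian motion for the metric \(T\)
\end{tabular}
\end{center}
In phase II the energy is carried by the roads and the mass by their complement. Mutual singularity of energy and mass is also the characteristic feature of Liouville Brownian motion, but here the process is not a time-change of planar Brownian motion. Its spectral dimension is \(4/\theta\), which ranges over \((2,4]\), as against the value \(2\) in Liouville quantum gravity \citep{RV}. In phase IV no change of time is needed, and the hitting times \(H_y\) of \(Y\) satisfy
\[
 \lim_{t\to0}\;2t\log\Prob_x[H_y\leq t]\quad=\quad-T(x,y)^2
\]
for all \(x,y\) on roads. So this diffusion recovers the metric. Phase III occurs only if \(\gamma<3\).

Two difficulties have to be overcome. First, outside phase I the limiting generator has singular measures for coefficients, and has rank one almost everywhere. Its action on smooth functions does not determine a process: a motion which ignores all crossings has the same action. Secondly, in phases II and III the limiting clock runs only during a null set of times. It is not clear that this clock exists, and in phase III it fails to be strictly increasing.

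The closest earlier results do not reach this situation. \citet{BCLR} prove convergence of harmonic functions on planar networks whose coordinates are harmonic, as ours are, but they require the limiting operator to be uniformly elliptic. This corresponds to phase I. \citet{DEA} study walks on \(\mathbb{Z}^2\) with conductances constant along lines. They find a superdiffusive limit when one of the two directions is heavy-tailed, and make conjectures for the case when both are. In our model all directions are heavy-tailed and there is no product structure. We replace ellipticity by the classical Lipschitz estimate for saddle surfaces of \citet{Rado} and \citet{vN}. The strategy of treating the path and the clock separately goes back to \citet{Stone}; see also \citet{CHK}.

The two subsections below fix notation and describe the limiting line measures. Sections \ref{sec:mart}--\ref{sec:clock} prepare deterministic tools: compactness of planar Markov martingales, identification of their limits, and convergence of clocks. Section \ref{sec:limit} estimates the clocks belonging to \(\Pi\) and proves the scaling limit (Theorem \ref{thm:limit}). Section \ref{sec:phases} establishes the phase diagram (Theorem \ref{thm:phases}). Section \ref{sec:further} obtains the spectral dimension (Theorem \ref{thm:spectral}), Varadhan's formula (Theorem \ref{thm:varadhan}) and the obstruction in higher dimensions (Theorem \ref{thm:higher}). Section \ref{sec:conclusion} lists some open questions.

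\subsection{Notation and standard facts}\label{sec:notation}

Write \([A]\) for the set of lines hitting \(A\). We normalize \(\mu_2\) so that \(\mu_2[A]=s\) for a segment of length \(s\), and hence \(\mu_2[A]=\pi s\) for a disc of radius \(s\). The roads of scale at least \(\rho\) have intensity \(\rho^{-1}\mu_2\). Therefore \(\Pi\) has the same law as \(c\Pi\), obtained by dilating the plane by \(c\) and multiplying all scales by \(c\).

Let \(V(x)\) be the greatest speed of a road through \(x\), or zero if there is none. A \emph{\(\Pi\)-path} is a locally Lipschitz path with \(|\xi'|\leq V(\xi)\) almost everywhere, and \(T(x,y)\) is the least duration of a \(\Pi\)-path from \(x\) to \(y\). The function \(V\) is upper semicontinuous. Since \(\gamma>2\), the Borel--Cantelli lemma gives \(V(x)\leq C(1+|x|)\), and so \(W^\eps\) does not explode. Constants \(c,C\) may depend on \(\Pi\), but never on \(\eps\).

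Discs are open. For a continuous Markov process \(X\) and a disc \(D\) with exit time \(\tau_D\), set
\[
 P_Df(x)=\E_x f(X_{\tau_D}),\qquad G_Dg(x)=\E_x\int_0^{\tau_D}g(X_t)\dd t .
\]
We write \(\tau(r)\) for the exit time from the disc of radius \(r\) centred at the starting point.

We use the following facts about a strongly local Dirichlet form \((\En,\Dom)\) on \(L^2(m)\) with core \(C_c^\infty\) \citep[Chapters 2 and 4--7]{FOT}.
\begin{itemize}
\item[(D1)] Elements of \(\Dom\) have quasi-continuous versions, unique up to sets of zero capacity, and we always use these versions. A norm-convergent sequence has a subsequence converging quasi-everywhere. By the Banach--Saks theorem, a pointwise limit of continuous functions which are bounded in \(\Dom\) is a quasi-continuous element of \(\Dom\).
\item[(D2)] There is an associated diffusion. From quasi-every starting point, it avoids a given set of zero capacity, and a given quasi-continuous function is continuous along its paths.
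\item[(D3)] If \(f\in\Dom\) and \(\sigma\) is the hitting time of a nearly Borel set \(A\), then \(\E_xf(X_\sigma)\) is quasi-continuous, belongs to the extended Dirichlet space, and is \(\En\)-orthogonal to all elements vanishing quasi-everywhere on \(A\). The same holds with exponential discounting. The elements of \(\Dom\) vanishing quasi-everywhere off \(D\) form the closure \(\Dom_D\) of \(C_c^\infty(D)\).
\item[(D4)] A positive continuous additive functional \(K\) has a Revuz measure \(\nu\), which charges no set of zero capacity and satisfies
\begin{equation}\label{eq:revuz}
 \int g(x)\,\E_x\Big[\int_0^{\tau_D}h(X)\dd K\Big]\,m(\mathrm{d}x)\quad=\quad\int h\,G_Dg\dd\nu\qquad(g,h\geq0).
\end{equation}
The \emph{support} of \(K\) is the set of points from which \(K\) increases at once. It carries \(\nu\), and its hitting time is the time of first increase of \(K\). If \(K\) is strictly increasing, then the Dirichlet form of \(X\circ K^{-1}\) is the closure of \((\En,C_c^\infty)\) in \(L^2(\nu)\).
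\end{itemize}

\subsection{Weighted line measures}\label{sec:weights}

A non-zero Radon measure \(M\) on line-space defines a \emph{length measure} \(m\), an energy \(\En\) and an operator \(L\), by
\begin{gather*}
 \int g\dd m=\int M(\mathrm{d}\ell)\int_\ell g\dd s,\qquad
 \En(f,g)=\frac12\int M(\mathrm{d}\ell)\int_\ell\partial_\ell f\,\partial_\ell g\dd s,\\
 \int g\,Lf\dd m=\frac12\int M(\mathrm{d}\ell)\int_\ell g\,\partial_\ell^2f\dd s .
\end{gather*}
Here \(s\) is arc length and \(\partial_\ell\) is differentiation along \(\ell\). The operator \(L\) annihilates affine functions, \(L|x|^2=1\), and \(Lf\) is bounded for \(f\in C_c^\infty\). Since \(\En(f,g)=-\int g\,Lf\dd m\), the form \((\En,C_c^\infty)\) is closable in \(L^2(m)\). Its closure \((\En,\Dom)\) is a regular strongly local Dirichlet form on \(\supp m\). Mollification and (D1) show that \(\Dom_D\) contains every Lipschitz function vanishing off \(D\).

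The process \(W^\eps\) has energy \(\frac12\sum v^{\kappa+1}\int_\ell(\partial_\ell f)^2\dd s\) and reversible measure \(\sum v^{\kappa-1}\dd s\), the sums being over the roads of \(\Net^\eps\). These weights are \(\rho^\alpha\) and \(\rho^\beta\), where
\[
 \alpha=\frac{\kappa+1}{\gamma-1},\qquad\beta=\frac{\kappa-1}{\gamma-1}.
\]
Thus phase I is \(\alpha\leq1\); phase II is \(\beta\leq1<\alpha\leq2\); phase III is \(\beta\leq1\), \(\alpha>2\); and phase IV is \(\beta>1\). Writing \(\bar a=\max\{a,1\}\), we have
\[
 \theta\;=\;2+\bar\beta-\bar\alpha\;\in\;(0,2],
\]
positivity being a consequence of \(\gamma>2\). For real \(a\) and \(\eps\leq\frac12\), define
\[
 Z_a=\begin{cases}\int_\eps^1\rho^{a-2}\dd\rho&\text{if }a\leq1,\\ 1&\text{if }a>1,\end{cases}
 \qquad M^a_\eps=\frac1{Z_a}\sum_{\rho\geq\eps}\rho^a\delta_\ell,
 \qquad M^a=\begin{cases}\mu_2&\text{if }a\leq1,\\ \sum\rho^a\delta_\ell&\text{if }a>1.\end{cases}
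\]

\begin{lem}\label{lem:lln}
For each \(a\), almost surely \(M^a\) is a Radon measure and \(M^a_\eps\to M^a\) vaguely as \(\eps\to0\).
\end{lem}
\begin{proof}
Take a relatively compact set of lines, of measure \(b>0\). The reciprocals of the scales of its roads form a Poisson process of rate \(b\), so the \(k\)-th largest scale satisfies \(\rho_k\sim b/k\). Hence \(\sum\rho_k^a\) converges if \(a>1\), while \(\sum_{\rho_k\geq\eps}\rho_k^a\sim bZ_a\) if \(a\leq1\). Apply this to the countably many rational boxes in line-space.
\end{proof}

The rescaled process to be studied is
\begin{equation}\label{eq:Yeps}
 Y^\eps_t\quad=\quad W^\eps(tZ_\beta/Z_\alpha).
\end{equation}

\section{Planar martingales and saddle surfaces}\label{sec:mart}

Each road leaves a crossing in two opposite directions with equal weights, so \(W^\eps\) is a local martingale. In this section we use nothing else, and measure time by quadratic variation.

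\begin{defn}
A \emph{unit martingale} is a continuous planar martingale \(X\) for which \(|X_t|^2-t\) is also a martingale. The class \(\Mart\) consists of the Markov families \(Q=(Q_x:x\in\Reals^2)\) of laws of unit martingales which are weakly continuous in the starting point \(x\). We write \(Q^n\to Q\) if \(Q^n_{x_n}\to Q_x\) weakly whenever \(x_n\to x\).
\end{defn}

Members of \(\Mart\) are strong Markov. Unit martingales satisfy \(\E|X_t-X_s|^4\leq C|t-s|^2\) with an absolute constant, so their laws are tight when the starting points are bounded. If \(D=\ball(z,R)\) and \(x\in\overline D\), then
\begin{equation}\label{eq:exit}
 \E_x\tau_D\quad=\quad R^2-|x-z|^2 .
\end{equation}
This is continuous in \(R\), so the exit times from \(D\) and \(\overline D\) agree almost surely. Thus \(\tau_D\) is an almost surely continuous functional of the path. It follows that \(P_Df\) and \(G_Df\) are continuous for bounded continuous \(f\), and that they converge uniformly when \(Q^n\to Q\).

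A unit martingale can be recovered from its walk on circles \citep[compare][]{Muller}.

\begin{lem}\label{lem:circles}
Let \(\tau_0=0\), and let \(\tau_{k+1}\) be the first time after \(\tau_k\) at which \(X\) is at distance \(r\) from \(X(\tau_k)\). For each \(t_0\), as \(r\to0\),
\[
 \sup_{t\leq t_0}\big|X_t-X(\tau_{\lfloor t/r^2\rfloor})\big|\;\to\;0
\]
in probability, uniformly over all unit martingales.
\end{lem}
\begin{proof}
The increments \(\tau_{k+1}-\tau_k\) have conditional mean \(r^2\). At any moment the remaining part of the current increment has conditional mean at most \(r^2\), so the conditional second moments are at most \(2r^4\). Doob's inequality gives \(\E\max_{k\leq t_0/r^2}|\tau_k-kr^2|^2\leq8t_0r^2\). Now use the modulus of continuity provided by the fourth moment bound.
\end{proof}

Planarity enters through the next lemma, which isolates the winding argument behind the estimate of Rad\'o and von Neumann.

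\begin{lem}\label{lem:pivot}
Let \(w\) be continuous on a closed disc \(\overline D\). Let \(p,x,y,q\) be distinct points in this order on a chord with end-points \(p,q\), and let \(n\) be a non-zero affine function vanishing on the chord. Then the following cannot hold for every real \(t\): \(p\) is joined to \(y\) by a path in \(\{w+tn>0\}\), and \(x\) is joined to \(q\) by a path in \(\{w+tn<0\}\).
\end{lem}
\begin{proof}
Suppose it does. Let \(\Theta(t)\) be the increment of \(\arg(\,\cdot-x)\) along a path from \(p\) to \(y\) in \(\{w+tn>0\}\). This does not depend on the path, because \(x\) is joined to infinity, through \(q\), in the complement of that set. A path admissible for \(t\) is admissible for nearby values, so \(\Theta\) is constant.

However \(w(p),w(y)>0\). Hence a path of two segments from \(p\) to \(y\), through a point where \(n>0\), is admissible for all large \(t\). Likewise such a path through a point where \(n<0\) is admissible for all large \(-t\). One of these gives \(\Theta=\pi\) and the other \(\Theta=-\pi\).
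\end{proof}

\begin{lem}[Lipschitz estimate]\label{lem:lip}
Let \(Q\in\Mart\), \(D=\ball(z,R)\) and \(f\in C^2(\overline D)\). Then \(u=P_Df\) is Lipschitz on \(\overline D\) with constant \(2\Lambda\), where \(\Lambda=\|\nabla f\|_\infty+R\|\nabla^2f\|_\infty\).
\end{lem}
\begin{proof}
We may suppose \(\Lambda>0\). If \(p\in\partial D\) then \(\E_x|X_{\tau_D}-p|^2=2\langle p-x,p-z\rangle\leq2R|x-p|\). Taylor expansion at \(p\) therefore gives
\begin{equation}\label{eq:barrier}
 |u(x)-u(p)|\quad\leq\quad\Lambda|x-p| .
\end{equation}

Let \(a\) be affine with slope at least \(2\Lambda\). We claim that \(\{u>a\}\) and \(\{u<a\}\) are connected subsets of \(\overline D\). Each of their components meets \(\partial D\), by optional stopping of \((u-a)(X)\) on leaving the component. On \(\partial D\), with a suitable angular coordinate \(\phi\), the function \(u-a\) is a constant plus \(g(\phi)-b\cos\phi\), where \(|g'|,|g''|\leq R\Lambda\leq b/2\). Its critical points lie in the two arcs where \(|\sin\phi|\leq\frac12\), and its second derivative does not vanish on either arc. So it has just two critical points, and its upper and lower level sets on the circle are connected. This proves the claim.

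Suppose that \(u(y)-u(x)>2\Lambda|y-x|\) for some \(x,y\in D\). Extend \([x,y]\) to a chord \([p,q]\), and let \(e\) be the unit vector from \(x\) towards \(y\). By \eqref{eq:barrier}, the function \(w=u-2\Lambda\langle e,\cdot\rangle\) is greater at each of \(p,y\) than at each of \(x,q\). Subtract a constant to make it positive at \(p,y\) and negative at \(x,q\). Every \(w+tn\) has the form \(u-a\) with \(a\) of slope at least \(2\Lambda\), so the claim contradicts Lemma \ref{lem:pivot}.
\end{proof}

\begin{cor}\label{cor:compact}
Every sequence in \(\Mart\) has a subsequence converging to a member of \(\Mart\).
\end{cor}
\begin{proof}
Let \(J_rf(x)=\E_xf(X_{\tau(r)})\), where \(f\) has two bounded continuous derivatives. Suppose \(|x-y|=h\leq r\), and put \(D=\ball(x,r+h)\). From either starting point, \eqref{eq:exit} gives \(\E|X_{\tau_D}-X_{\tau(r)}|^2\leq3rh\). By Lemma \ref{lem:lip},
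\[
 |J_rf(x)-J_rf(y)|\quad\leq\quad2\Lambda h+2\|\nabla f\|_\infty\sqrt{3rh}.
\]
By mollification, \(J_r\) carries bounded uniformly equicontinuous families to families of the same kind, uniformly in \(Q\). So do its iterates. Lemma \ref{lem:circles} now shows that, for \(f\in C_0(\Reals^2)\) and \(t\geq0\), the functions \(Q_tf(x)=\E_xf(X_t)\) are equicontinuous as \(Q\) ranges over \(\Mart\). They are also uniformly continuous in \(t\) and uniformly small at infinity, since \(\E|X_t-X_s|^2=|t-s|\).

Along a subsequence, therefore, \(Q^n_tf\) converges uniformly for all \(t\) and \(f\). The limit is a Feller semigroup, and finite-dimensional distributions converge. The fourth moment bound yields tightness and preserves both martingale properties.
\end{proof}

For rough boundary data we must exclude the possibility that the process follows a narrow strip. A related alternative for discrete harmonic functions appears in \citet{CLR}.

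\begin{lem}[Interior estimate]\label{lem:interior}
Let \(Q\in\Mart\), \(D=\ball(z,2r)\) and \(0<h<r\). Let \(\omega(h)\) be the supremum, over starting points in \(\ball(z,r)\) and closed strips of width \(h\), of the probability that \(X\) stays in the strip until \(\tau_D\). If \(f\) is measurable and \(|f|\leq1\), then
\[
 |P_Df(x)-P_Df(y)|\quad\leq\quad\frac{2|x-y|}{h}+4\omega(h)\qquad\text{for }x,y\in\ball(z,r).
\]
\end{lem}
\begin{proof}
This is a bound on total variation, so we may take \(f\) to be continuous. Put \(u=P_Df\), and suppose that \(\delta=u(y)-u(x)-2|x-y|/h\) exceeds \(4\omega(h)\). Define \(p,q,e,n\) as before. Let \(a_0\) be the affine function with gradient \(2e/h\) for which \(a_0(x)=u(x)+\delta/2\) and \(a_0(y)=u(y)-\delta/2\). Both values lie in \([-1,1]\), so \(a_0(p)<-1\) and \(a_0(q)>1\).

Put \(a_t=a_0-tn\). The convex set \(\overline D\cap\{a_t<-1\}\) contains \(p\) and lies in \(\{u>a_t\}\). If the component of \(y\) in \(\{u>a_t\}\) misses \(p\), then it lies in the strip \(\{|a_t|\leq1\}\), whose width is at most \(h\). In that case \(u-a_t\leq2\) on the component, and optional stopping gives \(\delta/2\leq2\omega(h)\), which is false. So \(y\) is joined to \(p\) in \(\{u>a_t\}\) for every \(t\). Similarly \(x\) is joined to \(q\) in \(\{u<a_t\}\). This contradicts Lemma \ref{lem:pivot}.
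\end{proof}

\section{Diffusions driven by line measures}\label{sec:driven}

\begin{defn}\label{def:driven}
A family \(Q\in\Mart\) is \emph{driven by} the line measure \(M\) if, for all \(f,g\in C_c^\infty\) and \(t>0\),
\[
 \int g\,Q_tf\dd m=\int f\,Q_tg\dd m,\qquad
 \int g\,(Q_tf-f)\dd m=\int_0^t\!\!\int(Q_sg)\,Lf\dd m\dd s .
\]
\end{defn}
In other words, \(Q\) is \(m\)-symmetric and its generator in \(L^2(m)\) extends \(L\). Brownian motion with covariance \(\frac12I\) is driven by \(\mu_2\). Suppose instead that \(M\) is carried by a locally finite set of lines. Run that Brownian motion until it hits one of the lines, and then run Walsh Brownian motion at unit Euclidean rate, with crossing weights given by \(M\). This \emph{network process} belongs to \(\Mart\). It is driven by \(M\), because smooth functions satisfy the Kirchhoff condition at every crossing.

\begin{lem}\label{lem:identify}
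If \(Q\) is driven by \(M\), then \(\supp m\) is invariant, and the restriction of \(Q\) to it has Dirichlet form \((\En,\Dom)\). In particular \(M\) determines \(Q_x\) for all \(x\in\supp m\).
\end{lem}
\begin{proof}
If \(f\in C_c^\infty\) vanishes on \(\supp m\) then so does \(Q_tf\), by symmetry and continuity. This gives invariance. Let \(Q'\) be the diffusion associated with \((\En,\Dom)\), and let \(\varpi\) be a probability measure with bounded, compactly supported \(m\)-density. Under both \(Q_\varpi\) and \(Q'_\varpi\), the process \(f(X_t)-\int_0^tLf(X_s)\dd s\) is a martingale for \(f\in C_c^\infty\). Localizing \(f=1,x_1,x_2,|x|^2\), we see that \(Q'_\varpi\) is the law of a unit martingale.

Fix a disc \(D\), and take \(f\in C_c^\infty\) and \(\psi\in C_c^\infty(D)\). For \(Q\), optional stopping gives \(P_Df-f=G_DLf\) and \(G_DL\psi=-\psi\), \(m\)-almost everywhere. By Lemma \ref{lem:lip}, \(P_Df-f\) is Lipschitz, and so belongs to \(\Dom_D\). The operator \(G_D\) is \(m\)-symmetric by time-reversal. Hence
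\[
 \En(P_Df-f,\psi)\;=\;-\int(G_DLf)\,L\psi\dd m\;=\;\int\psi\,Lf\dd m\;=\;-\En(f,\psi).
\]
Thus \(P_Df\in f+\Dom_D\) is \(\En\)-orthogonal to \(\Dom_D\). There is only one such function, since Poincar\'e's inequality on the chords of \(D\) gives \(\int\psi^2\dd m\leq C\En(\psi,\psi)\) on \(\Dom_D\). By (D3) and (D1), the functions \(P_Df\) for \(Q\) and \(Q'\) agree quasi-everywhere.

Apply this to countably many \(f\) and to all rational discs, and exhaust other discs by rational ones. Off a single set of zero capacity, which \(Q'_\varpi\) does not visit, the two processes have the same exit law from every disc. Their walks on circles have the same law, so \(Q_\varpi=Q'_\varpi\) by Lemma \ref{lem:circles}. The last assertion follows from continuity in \(x\).
\end{proof}

\begin{cor}\label{cor:stable}
Suppose that \(Q^n\) is driven by \(M_n\), and that \(M_n\to M\neq0\) vaguely. Then some \(Q\in\Mart\) is driven by \(M\), and \(Q^n_{x_n}\to Q_x\) whenever \(x_n\to x\in\supp m\).
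\end{cor}
\begin{proof}
Along a subsequence given by Corollary \ref{cor:compact}, the semigroups converge uniformly. Each side of each identity in Definition \ref{def:driven} is then the \(M_n\)-integral of a uniformly convergent sequence of continuous functions, with a common compact support in line-space. So every subsequential limit is driven by \(M\), and Lemma \ref{lem:identify} applies.
\end{proof}

From now on \(m\), \(\En\) and \(\Dom\) are those of \(M^\alpha\). We write \(\nu\), \(m_\eps\) and \(\nu_\eps\) for the length measures of \(M^\beta\), \(M^\alpha_\eps\) and \(M^\beta_\eps\). Both \(m\) and \(\nu\) have full support. Let \(Q^\eps\) be the network process of \(M^\alpha_\eps\). By Lemma \ref{lem:lln} and Corollary \ref{cor:stable}, almost surely
\begin{equation}\label{eq:Qconv}
 Q^\eps\;\to\;Q,\qquad\text{the unique member of }\Mart\text{ driven by }M^\alpha .
\end{equation}

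\begin{lem}[No straight runs]\label{lem:runs}
Fix a disc, and let \(\omega\) and \(\omega_\eps\) be the functions of Lemma \ref{lem:interior} for \(Q\) and \(Q^\eps\). Then \(\omega(h)\) and \(\limsup_{\eps\to0}\omega_\eps(h)\) tend to zero with \(h\).
\end{lem}
\begin{proof}
Staying in a closed strip until \(\tau_D\) is a closed event. If either assertion fails, then compactness and \eqref{eq:Qconv} produce a point \(x\in D\) and a line \(\ell\) such that, with positive \(Q_x\)-probability, \(X\) stays on \(\ell\) until \(\tau_D\). This is impossible if \(\alpha\leq1\), when \(X\) is Brownian motion.

Let \(\alpha>1\). The points \(z\) where \(\ell\) is crossed by a road form a countable dense subset of \(\ell\). As \(r\to0\), the image of \(M^\alpha\) under \(y\mapsto(y-z)/r\) converges vaguely to the measure given by the one or two roads through \(z\). By Corollary \ref{cor:stable}, \((X_{r^2t}-z)/r\) converges under \(Q_z\) to the network process on these roads. Hence \(\liminf_{t\to0}Q_z[X_t\notin\ell]>0\), and by Blumenthal's zero-one law \(X\) leaves \(\ell\) immediately from \(z\). A path running along \(\ell\) from \(x\) meets such a point before \(\tau_D\), so the strong Markov property gives a contradiction.
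\end{proof}

\section{Clocks}\label{sec:clock}

Let \(q_\eps=(Z_\alpha/Z_\beta)V^{-2}\) on \(\Net^\eps\), and \(q_\eps=0\) elsewhere, so that \(\nu_\eps=q_\eps m_\eps\). Define
\[
 K^\eps_t=\int_0^tq_\eps(X_s)\dd s,\qquad k_\eps(r)=\sup_{|x|\leq R}\E^\eps_xK^\eps_{\tau(r)} .
\]
If \(x\in\Net^\eps\), then \(X\circ(K^\eps)^{-1}\) under \(Q^\eps_x\) is the process \(Y^\eps\) of \eqref{eq:Yeps}. We now show that the clocks \(K^\eps\) converge, provided that
\begin{equation}\label{eq:kato}
 \lim_{r\to0}\;\limsup_{\eps\to0}\;k_\eps(r)\;=\;0\qquad\text{for every }R.
\end{equation}
This condition will be verified in Section \ref{sec:limit}.

\begin{lem}\label{lem:clock}
Assume \eqref{eq:kato}. Then \(Q\) has a finite positive continuous additive functional \(K\), defined from every starting point, with Revuz measure \(\nu\) and the following properties.
\begin{itemize}
\item[(a)] If \(x_\eps\to x\), then \((X,K^\eps)\) under \(Q^\eps_{x_\eps}\) converges in law to \((X,K)\) under \(Q_x\), locally uniformly in time.
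\item[(b)] For bounded Borel \(g\), the functions \(G_Dg\) and \(x\mapsto\E_x\int_0^{\tau_D}g(X)\dd K\) are continuous in \(D\).
\item[(c)] From every starting point, almost surely, \(\{t:X_t\in N\}\) is Lebesgue-null if \(m(N)=0\), and \(\mathrm{d}K\)-null if \(\nu(N)=0\).
\end{itemize}
\end{lem}
\begin{proof}
Fix a disc \(D\subseteq\ball(\origin,R)\), and let \(U_\eps(x)=\E^\eps_xK^\eps_{\tau_D}\). Consider a stopping time \(\zeta\leq\tau_D\). By Wald's identity, the mean number of steps of the walk on circles which begin before \(\zeta\) is at most \(1+\E^\eps_x\zeta/r^2\). Thus
\begin{equation}\label{eq:wald}
 \E^\eps_xK^\eps_\zeta\quad\leq\quad k_\eps(r)\,\big(1+\E^\eps_x\zeta/r^2\big).
\end{equation}
With \eqref{eq:exit}, this shows that as \(\eps\to0\) the functions \(U_\eps\) are uniformly bounded, and uniformly small near \(\partial D\). If \(B=\ball(z,2r)\subseteq D\), then \(0\leq U_\eps-P^\eps_BU_\eps\leq k_\eps(3r)\) on \(\ball(z,r)\). So Lemmas \ref{lem:interior} and \ref{lem:runs} show that the \(U_\eps\) are asymptotically equicontinuous. Every sequence \(\eps\to0\) therefore has a subsequence along which \(U_\eps\) converges uniformly to a continuous \(U\). For bounded continuous \(g\), symmetry gives \(\int gU_\eps\dd m_\eps=\int G^\eps_Dg\dd\nu_\eps\), whence
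\begin{equation}\label{eq:potential}
 \int gU\dd m\quad=\quad\int G_Dg\dd\nu .
\end{equation}
This determines \(U\), so the whole family converges.

We recall a standard inequality. Let \(A,A'\) be positive continuous additive functionals, stopped at \(\tau_D\), with bounded potentials \(F(x)=\E_xA_{\tau_D}\) and \(F'(x)=\E_xA'_{\tau_D}\). Then \(\E_x(A_{\tau_D}-A'_{\tau_D})^2=2\E_x\int(F-F')(X)\dd(A-A')\), and \(A_t-A'_t+(F-F')(X_{t\wedge\tau_D})\) is a martingale. By Doob's inequality,
\begin{equation}\label{eq:energy}
 \E_x\sup_t|A_t-A'_t|^2\quad\leq\quad C\,\|F-F'\|_\infty\big(\|F\|_\infty+\|F'\|_\infty\big).
\end{equation}

For \(\delta>0\), let \(g_{\eps,\delta}(x)=\big(U_\eps(x)-\E^\eps_xU_\eps(X_{\delta\wedge\tau_D})\big)/\delta\geq0\). As \(\eps\to0\) this converges uniformly to a continuous function \(g_\delta\). Moreover
\[
 G^\eps_Dg_{\eps,\delta}(x)\quad=\quad\frac1\delta\int_0^\delta\E^\eps_xU_\eps(X_{s\wedge\tau_D})\dd s ,
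\]
which is within \(2k_\eps(\sqrt\delta)\) of \(U_\eps(x)\), by \eqref{eq:wald}. Consequently \(G_Dg_\delta\to U\) uniformly as \(\delta\to0\). By \eqref{eq:energy}, along a sufficiently fast sequence \(\delta\to0\), the functionals \(\int_0^{t\wedge\tau_D}g_\delta(X_s)\dd s\) converge uniformly in \(t\), almost surely under every \(Q_x\). The limit is a continuous additive functional up to time \(\tau_D\), with potential \(U\). Also by \eqref{eq:energy}, \(K^\eps\) is approximated up to \(\tau_D\) by \(\int g_{\eps,\delta}(X_s)\dd s\), uniformly for small \(\eps\). For fixed \(\delta\) this last integral converges in law jointly with \(X\). This proves (a) up to time \(\tau_D\).

For nested discs, the identity \(U_\eps^{D}=U_\eps^{D'}-P^\eps_DU_\eps^{D'}\) passes to the limit. So the functionals are consistent, by \eqref{eq:energy}, and they define \(K\) and give (a) in full. Comparing \eqref{eq:potential} with \eqref{eq:revuz} identifies the Revuz measure as \(\nu\), since the functions \(G_Dg\) are dense in \(C_0(D)\).

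The argument for equicontinuity of \(U_\eps\), applied to \(Q\) itself, proves (b). For (c), take \(g=1_N\) in (b). The resulting continuous function vanishes \(m\)-almost everywhere by \eqref{eq:revuz}, and so vanishes everywhere.
\end{proof}

\section{The scaling limit}\label{sec:limit}

We turn to condition \eqref{eq:kato}. Fix \(R\geq1\) and a small \(\delta>0\). Say that a road is of \emph{class \(j\)} if \(2^{-j}\leq\rho<2^{1-j}\), and put \(s_j=2^{-j(1-\delta)}\).

\begin{lem}\label{lem:count}
Almost surely there is \(j_0\geq1\) such that, for all \(j\geq j_0\), \(|x|\leq R\) and \(s_j\leq s\leq R\),
\begin{itemize}
\item[(a)] every segment of length \(s\) starting at \(x\) is hit by at least \(cs2^j\) roads of class \(j\);
\item[(b)] \(\ball(x,s)\) is hit by at most \(Cs2^j\) roads of class \(j\).
\end{itemize}
\end{lem}
\begin{proof}
Class \(j\) has intensity \(2^{j-1}\mu_2\). Move the end-points of the segment to nearest points \(x',y'\) of \(2^{-j}\mathbb{Z}^2\). A line which hits the segment from \(x'\) to \(y'\), but misses the closed discs of radius \(2^{-j}\) about these points, hits the original segment. For large \(j\) such lines have measure at least \(s/2\). For (b), enclose the disc in one with lattice centre and dyadic radius at most \(4s\). We are left with \(O(2^{4j})\) Poisson variables, each of mean at least \(c2^{j\delta}\). Chernoff's bound and the Borel--Cantelli lemma complete the proof.
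\end{proof}

The next lemma bounds a Green function using only the weight of the lines which cross a segment. It is unaffected by the presence of very fast roads nearby.

\begin{lem}\label{lem:green}
Let \(x\in\Net^\eps\), and suppose that the lines hitting any given segment of length \(s\) from \(x\) have \(M^\alpha_\eps\)-mass at least \(M_*\). Then for Borel \(g\geq0\),
\[
 \E^\eps_x\int_{\tau(s)}^{\tau(2s)}g(X_t)\dd t\quad\leq\quad\frac{2s}{M_*}\int_{\ball(x,2s)}g\dd m_\eps .
\]
\end{lem}
\begin{proof}
Let \(G\) and \(G'\) be the Green functions, with pole \(x\) and relative to \(m_\eps\), of the finite networks inside \(\ball(x,2s)\) and \(\ball(x,s)\). Let \(\Delta=G(y)\) be the maximum of \(G\) on the circle of radius \(s\). The maximum principle gives \(G-G'\leq\Delta\) everywhere, so it suffices to show that \(\Delta\leq2s/M_*\).

Take \(0<t<\Delta\). By the maximum principle again, \(y\) is joined to \(x\) by a path in \(\{G>t\}\). Every line hitting the segment from \(x\) to \(y\) meets this path. Along each such road, \(G\wedge t\) rises from \(0\) to \(t\) and returns to \(0\) within a chord of length at most \(4s\). Writing \(\En_\eps\) for the energy of \(M^\alpha_\eps\), we obtain
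\[
 t\;=\;\En_\eps(G,G\wedge t)\;=\;\En_\eps(G\wedge t,G\wedge t)\;\geq\;M_*\,t^2/(2s).\qedhere
\]
\end{proof}

\begin{lem}\label{lem:kato}
Almost surely, for all \(R\) and \(\delta'>0\), there is \(C\) such that
\[
 \limsup_{\eps\to0}k_\eps(r)\quad\leq\quad Cr^{\theta-\delta'}\qquad\text{for }r\leq\tfrac12 .
\]
In particular \eqref{eq:kato} holds.
\end{lem}
\begin{proof}
The clock does not run until \(X\) reaches \(\Net^\eps\). On doubling \(r\) and increasing \(R\), we may therefore suppose that \(x\in\Net^\eps\) and \(r\leq1\). Define \(J\) by \(2^{-J}<\eps\leq2^{1-J}\). Thus \(\Net^\eps\) contains all roads of class less than \(J\), and none of class greater than \(J\). For \(j_0\leq j\leq J\) put \(z_a(j)=2^{j(1-a)}/Z_a\). Then \(z_a(j)\) is comparable to \(2^{-(J-j)(1-a)}\) if \(a<1\), and to \(1/J\) if \(a=1\).

Suppose \(2s_J\leq s\leq R\), and let \(i\leq J-1\) be the least index \(i\geq j_0\) with \(s_i\leq s\). By Lemma \ref{lem:count}(a), we can take \(M_*=cs\sum_{j=i}^{J-1}z_\alpha(j)\) in Lemma \ref{lem:green}. Retain the first term of the sum if \(\alpha>1\), and the last if \(\alpha<1\). If \(\alpha=1\), use \((J-i)/J\geq1/(i+1)\). In every case
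\begin{equation}\label{eq:cross}
 M_*\quad\geq\quad c\,s^{\bar\alpha+O(\delta)} .
\end{equation}

On roads of class \(j\) we have
\begin{equation}\label{eq:q}
 q_\eps\quad\leq\quad C\,z_\beta(j)/z_\alpha(j)\quad\leq\quad C\,j\,2^{j(2-\theta)} .
\end{equation}
This is immediate when \(\alpha>1\). When \(\alpha\leq1\), the ratio is at most \(CJ2^{-(J-j)(\alpha-\beta)}\leq Cj\).

Now divide \(K^\eps_{\tau(r)}\) into three parts. The first is accumulated on roads of class less than \(j_0\). There \(q_\eps\leq C\), so this part has mean at most \(Cr^2\).

The second is accumulated on roads of class \(j\geq j_0\) before time \(\tau(4s_j)\). By \eqref{eq:exit} and \eqref{eq:q}, its mean is at most
\[
 C\sum_jj\,2^{j(2-\theta)}\min\{r,4s_j\}^2\quad\leq\quad Cr^{\theta-O(\delta)} .
\]

The remainder is accumulated between the times \(\tau(s)\) and \(\tau(2s)\), for \(s=r/2,r/4,\ldots\), on classes with \(2s_j\leq s\). By Lemma \ref{lem:count}(b), the \(\nu_\eps\)-mass of these classes in \(\ball(x,2s)\) is at most
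\[
 Cs^2\sum_{j\leq J:\;2s_j\leq s}z_\beta(j)\quad\leq\quad Cs^{1+\bar\beta}.
\]
By Lemma \ref{lem:green} and \eqref{eq:cross}, each \(s\) contributes at most \(Cs^{2+\bar\beta-\bar\alpha-O(\delta)}=Cs^{\theta-O(\delta)}\) to the mean. Sum over \(s\), and choose \(\delta\) small.
\end{proof}

\begin{thm}[Quenched scaling limit]\label{thm:limit}
Suppose \(\gamma>2\) and \(\kappa\geq0\). For almost every \(\Pi\), the following hold for all \(x\in\Reals^2\).
\begin{enumerate}
\item \(K_\infty=\infty\) almost surely under \(Q_x\). Thus \(Y=X\circ K^{-1}\) is defined for all time, where \(K^{-1}\) is the right-continuous inverse.
\item If \(x_\eps\in\Net^\eps\) and \(x_\eps\to x\), then \(Y^\eps\) started at \(x_\eps\) converges in law to \(Y\) under \(Q_x\), in the topology of convergence in measure on bounded time intervals.
\item For \(c>0\), the process \(cY(t/c^\theta)\) is the corresponding limit for \(c\Pi\), started at \(cx\).
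\end{enumerate}
\end{thm}
\begin{proof}
Lemmas \ref{lem:clock} and \ref{lem:kato} provide \(K\). On replacing \(\Pi\) by \(c\Pi\), the measure \(M^a\) is replaced by \(c^{\bar a}\) times its image under dilation. By Lemma \ref{lem:identify} and \eqref{eq:potential}, the pair \((X_t,K_t)\) is replaced by \((cX_{t/c^2},c^\theta K_{t/c^2})\). This proves the third assertion.

It also shows that, when we start at \(\origin\) and average over \(\Pi\), the law of \(K_\infty\) is invariant under multiplication by \(c^\theta\). Hence \(K_\infty\in\{0,\infty\}\) almost surely. By translation invariance, for almost every \(\Pi\) this holds from all rational starting points.

Let \(f(x)=Q_x[K_\infty<\infty]\). Then \(f=P_Df\) for every disc, so \(f\) is continuous by Lemmas \ref{lem:interior} and \ref{lem:runs}. By the Markov property,
\[
 \E_x\int_0^{\tau_D}f(X)\dd K\quad=\quad\E_x[K_{\tau_D};\,K_\infty<\infty].
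\]
This vanishes for rational \(x\), and hence for all \(x\) by Lemma \ref{lem:clock}(b). Now \eqref{eq:revuz} gives \(\int f\,G_D1\dd\nu=0\). Since \(\nu\) has full support, \(f=0\), proving the first assertion.

Finally, use Skorokhod's representation to make the convergence in Lemma \ref{lem:clock}(a) almost sure. The inverse clocks then converge at every continuity point of \(K^{-1}\), which gives the second assertion.
\end{proof}

\section{The four phases}\label{sec:phases}

The convergence in Theorem \ref{thm:limit} is locally uniform when \(K\) is strictly increasing. If \(\beta\leq1<\alpha\), then \(\nu\) is a multiple of area, while \(m\) lives on the roads. Strict increase then depends on whether a function of finite energy can be positive on a road, yet vanish almost everywhere in the plane. The next two lemmas show that this is possible exactly when \(\alpha>2\).

When \(\alpha>1\), convergence in \(\Dom\) implies convergence in \(W^{1,2}\) along each road. Consequently every point of a road has positive capacity, every \(f\in\Dom\) is continuous along each road, and \(\En(f,f)=\frac12\sum\rho^\alpha\int_\ell(\partial_\ell f)^2\dd s\). We write \(\En_B(f)\) for the part of this sum arising from a set \(B\).

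\begin{lem}\label{lem:trace}
In phase II, almost surely, every bounded \(f\in\Dom\) which vanishes Lebesgue-almost everywhere also vanishes on every road.
\end{lem}
\begin{proof}
Fix a deterministic line \(\ell_0\). For a disc \(B\) of radius \(s\) centred on \(\ell_0\), let
\[
 \Gamma(B)\;=\;\inf\Big\{\En_B(g)+s^{\alpha-3}\int_Bg^2\dd x\;:\;g\in C_c^\infty(\Reals^2),\ g\geq1\text{ on }\ell_0\cap B\Big\}.
\]
By scaling, \(\Gamma(B)\) is distributed as \(s^{\alpha-1}\Gamma_1\), where \(\Gamma_1\) corresponds to a unit disc.

We claim that \(\Gamma_1>0\) almost surely. Otherwise there are admissible \(g_n\) for which both terms tend to zero. By smooth truncation we may suppose \(0\leq g_n\leq1\). Then \(g_n\to1\) on every road chord of \(B\) which crosses \(\ell_0\). Every other road chord meets one of these, so \(g_n\to1\) on all roads in \(B\). For \(\eta\in C_c^\infty(B)\), dominated convergence now gives \(\eta(1-g_n)\to0\) in \(\Dom\). Area is a multiple of the Revuz measure \(\nu\), and so charges no set of zero capacity. By (D1), a subsequence of \(g_n\) tends to \(1\) almost everywhere on \(\{\eta\neq0\}\). This contradicts \(\int_Bg_n^2\dd x\to0\).

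Divide a segment \(I\subset\ell_0\) into \(n\) equal parts, of length \(2s\). Let \(\Sigma_n\) be the sum of \(\Gamma(B)\) over the discs having these parts as diameters. By Markov's inequality, with probability at least \(1-2\Prob[\Gamma_1<b]\), at least half of the terms are at least \(bs^{\alpha-1}\). Since \(\alpha\leq2\), the product \(ns^{\alpha-1}\) is bounded below. Letting \(b\to0\), we find that \(\limsup_n\Sigma_n>0\) almost surely. By the Slivnyak--Mecke formula, this holds simultaneously for every road \(\ell_0\) and every rational segment of it, when \(\ell_0\) itself is omitted from the energies.

Now suppose that \(f\) vanishes almost everywhere, but not on the road \(\ell_0\). After multiplying by a constant, we have \(f\geq2\) on some rational segment \(I\). Approximate \(f\) by uniformly bounded smooth functions, converging in \(\Dom\) and quasi-everywhere. These converge uniformly on \(I\), and tend to zero Lebesgue-almost everywhere. Hence \(\Sigma_n\) is at most the energy of \(f\) in \(\{0<\dist(\cdot,\ell_0)<s\}\). This tends to zero as \(n\to\infty\), which is a contradiction.
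\end{proof}

\begin{lem}\label{lem:notrace}
In phase III, almost surely, for every point \(z\) of every road there is \(f\in\Dom\) such that \(f\geq0\), \(f(z)=1\), and \(f=0\) Lebesgue-almost everywhere.
\end{lem}
\begin{proof}
Choose \(N>2\pi\) with \(N^{\alpha-2}>2\pi\), and put \(r_j=N^{-j}\). Define
\[
 \chi_j(x)\quad=\quad\big(1-\dist(x,\Net^{r_j})/r_{j+1}\big)_+ .
\]
Fix \(k\), and \(\eta\in C_c^\infty\) with \(0\leq\eta\leq1\). Let \(f_n=\min\{\eta,\chi_k,\ldots,\chi_n\}\), and let \(O_j\) be the set where \(\chi_k,\ldots,\chi_j\) are all positive.

We first bound \(p_j=\Prob[\origin\in O_j]\). Say that a road \emph{serves} the index \(i\) if it has scale at least \(r_i\) and passes within \(r_{i+1}\) of \(\origin\). Each road serves an interval of indices. The mean number of roads serving a given block of \(l\) consecutive indices is \(\pi N^{-l}\). If \(\origin\in O_j\), then \(\{k,\ldots,j\}\) can be divided into blocks served by distinct roads. There are \(2^{j-k}\) possible divisions, so the Mecke formula gives \(p_j\leq(2\pi/N)^{j-k+1}\).

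At almost every point of a road, the derivative of \(f_n\) is either zero, or that of \(\eta\), or that of some \(\chi_j\) at a point of \(O_j\). Moreover \(\chi_j\) is constant on the roads of \(\Net^{r_j}\), and the slower roads are independent of \(O_j\). Therefore \(\sup_n\En(f_n,f_n)\) is at most \(\En(\eta,\eta)\) plus a random variable of mean at most
\[
 C\sum_{j\geq k}r_{j+1}^{-2}\,p_j\int_0^{r_j}\rho^{\alpha-2}\dd\rho
 \quad\leq\quad C\sum_{j\geq k}\big(2\pi N^{2-\alpha}\big)^j\quad<\quad\infty,
\]
where the constants are deterministic. By (D1), \(f=\lim f_n\) belongs to \(\Dom\). It equals \(\eta\) on \(\Net^{r_k}\), and it vanishes almost everywhere because \(p_j\to0\). Countably many choices of \(k\) and \(\eta\) cover all points of all roads.
\end{proof}

\begin{thm}[Phase diagram]\label{thm:phases}
For almost every \(\Pi\), the following hold from every starting point.
\begin{enumerate}
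\item In phases I, II and IV, the convergence of Theorem \ref{thm:limit} holds in the locally uniform topology. The limit \(Y\) is a conservative \(\nu\)-symmetric diffusion, whose law depends continuously on its starting point. Its Dirichlet form is the closure of \((\En,C_c^\infty)\) in \(L^2(\nu)\).
\item In phase I, \(Y\) is Brownian motion with covariance \(\frac12I\).
\item In phase II, \(Y\) spends zero time on the roads, but acquires all its quadratic variation there. In phase IV it spends almost all its time on the roads.
\item In phase III, no sequence of the processes \(Y^\eps\) with \(\eps\to0\) is tight in the locally uniform topology. If the starting point \(x\) lies on a road, then \(Y_0\neq x\) almost surely.
\end{enumerate}
\end{thm}
\begin{proof}
In phase I we have \(M^\alpha=M^\beta=\mu_2\), so \(X\) is Brownian motion and \(K_t=t\).

In phases II and IV, let \(\sigma\) be the time of first increase of \(K\), and let \(N\) be the complement of the support of \(K\). Then \(\nu(N)=0\) by (D4). We claim that \(m(N)=0\). In phase IV this holds because \(m=V^2\nu\). In phase II consider
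\[
 f(x)\;=\;\E_x[\sigma\wedge\tau_D]\;=\;G_D1(x)-\E_x\,G_D1(X_{\sigma\wedge\tau_D}).
\]
This bounded, compactly supported function belongs to \(\Dom\), by \eqref{eq:exit} and (D3). It is positive precisely on \(N\cap D\). By Lemma \ref{lem:trace} it vanishes on the roads, and the claim follows.

By Lemma \ref{lem:clock}(c), from any starting point there is a dense set of times \(t\) at which \(X_t\notin N\) almost surely. So \(K\) is strictly increasing, and the inverse clocks in the proof of Theorem \ref{thm:limit} converge locally uniformly. Continuity in the starting point follows by a diagonal argument, since convergence holds for all \(x_\eps\to x\). The Dirichlet form is given by (D4). The third assertion follows from Lemma \ref{lem:clock}(c), because the quadratic variation of \(Y\) is \(K^{-1}\).

In phase III, start at a point \(z\) of a road, and take \(f\) from Lemma \ref{lem:notrace}. The point has positive capacity, so \(f(X_t)\) is continuous by (D2). By Lemma \ref{lem:clock}(c), \(K\) does not increase while \(f(X)>0\). Hence \(\sigma>0\), and \(Y_0=X_\sigma\) satisfies \(f(Y_0)=0\).

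From an arbitrary starting point, \(X\) is on a road at almost all times. So \(K\) almost surely has an interval of constancy, and \(X\) is not constant on any interval. In the Skorokhod representation of Lemma \ref{lem:clock}(a), \(Y^\eps\) must therefore cover a fixed positive distance in a time tending to zero. This excludes tightness.
\end{proof}

\begin{rem}
At the boundary between phases II and III, a road of speed \(v\) has conductivity \(v^{2(\gamma-1)}\). The exponent \(2(\gamma-1)\) is also critical for the random flights of \citet{Kendall20}, being the value at which their speed is neighbourhood-recurrent.
\end{rem}

\section{Further properties of the limiting diffusions}\label{sec:further}

We first find the spectral dimension in phase II, defined as twice the growth exponent of the eigenvalue counting function.

\begin{thm}[Spectral dimension]\label{thm:spectral}
In phase II, almost surely, \(Y\) killed on leaving a disc \(D\) has a bounded heat kernel at each positive time, and its eigenvalues satisfy \(\lambda_k=k^{\theta/2+o(1)}\). Thus the spectral dimension is
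\[
 \frac4\theta\quad=\quad\frac{4(\gamma-1)}{3\gamma-4-\kappa}.
\]
\end{thm}
\begin{proof}
Let \(g\) be continuous and supported in \(D\), with \(0\leq g\leq1\). Apply Lemma \ref{lem:kato} up to time \(\tau(r)\). Thereafter apply Lemma \ref{lem:green} and \eqref{eq:cross} to \(gq_\eps\), with \(s=r,2r,4r,\ldots\), until \(s\) exceeds the diameter of \(D\). Let \(\eps\to0\), and note that \(1-\alpha=\theta-2\). For any small \(\delta>0\) we obtain
\[
 \sup_x\;\E_x\int_0^{\tau_D}g(X)\dd K\quad\leq\quad Cr^{\theta-\delta}+Cr^{\theta-2-\delta}\int g\dd x .
\]
Let \(g\) increase to the indicator of an open set \(U\subseteq D\), and take \(r=c\Leb(U)^{1/2}\). The mean exit time of \(Y\) from \(U\) is then at most \(C\nu(U)^p\), where \(p=(\theta-\delta)/2\). Hence \(\lambda_1(U)\geq c\,\nu(U)^{-p}\) for all open \(U\subseteq D\). For a regular Dirichlet form, this Faber--Krahn inequality implies that the killed semigroup has a kernel bounded by \(Ct^{-1/p}\) \citep[Section 5]{GH}. So the spectrum is discrete, and taking the trace at \(t=1/\lambda_k\) gives \(k\leq C\lambda_k^{1/p}\).

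Conversely, for small dyadic \(s\), place at least \(cs^{-2}\) disjoint discs of radius \(s\) in \(D\), each carrying a rescaled copy of one smooth bump. Each Rayleigh quotient is distributed as \(s^{-\theta}\xi\), where \(\xi\) is at most a fixed multiple of \(M^\alpha[\ball(\origin,1)]\). This variable has finite moments of all orders below \(1/\alpha\). The probability that more than half the quotients exceed \(s^{-\theta-\delta}\) is at most \(2\Prob[\xi>s^{-\delta}]\), which is summable. The minimax principle gives \(\lambda_k\leq Ck^{(\theta+\delta)/2}\).
\end{proof}

In phase IV the Dirichlet form of \(Y\) can be written as
\[
 \En(f,f)\;=\;\frac12\int|\grad f|^2\dd\nu,\qquad\text{where }\grad f=v\,\partial_\ell f\text{ on the road }(\ell,v).
\]
Since \(\grad\) is differentiation with respect to travel time, \(Y\) is a Brownian motion for \(T\). General theory gives short-time asymptotics between sets of positive measure, in terms of an abstract intrinsic distance \citep{HR}. We prove a point-to-point version of the formula of \citet{Varadhan}, with \(T\) itself as the distance. The test functions are those of \citet{Agmon} and \citet{Moser}.

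\begin{thm}[Varadhan's formula]\label{thm:varadhan}
In phase IV, let \(H_y\) be the hitting time of \(y\) by \(Y\). Almost surely, for all distinct \(x,y\) lying on roads,
\[
 \lim_{\lambda\to\infty}\frac1\lambda\log\E_xe^{-\lambda^2H_y/2}=-T(x,y),
 \qquad
 \lim_{t\to0}\;2t\log\Prob_x[H_y\leq t]=-T(x,y)^2 .
\]
\end{thm}
\begin{proof}
The two limits are equivalent, by de Bruijn's Tauberian theorem \citep[Theorem 4.12.9]{BGT}. Let \(\lambda\geq1\) and \(u(x)=\E_xe^{-\lambda^2H_y/2}\), and write \(\|\cdot\|\) for the norm of \(L^2(\nu)\). Points of roads have positive capacity for \(Y\), as they do for \(X\). By (D3), \(u\) minimizes \(\|\grad u\|^2+\lambda^2\|u\|^2\) subject to \(u(y)=1\). The minimum \(A_\lambda\) is at most \(C\lambda^2\), and for all \(g\) in the domain of the form,
\begin{equation}\label{eq:weak}
 \int\big(\grad u\,\grad g+\lambda^2ug\big)\dd\nu\quad=\quad A_\lambda\,g(y).
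\end{equation}

\emph{Upper bound.} For \(h>0\), let \(T_h\) be least travel time under the speed limit \(\max\{V,h\}\), and put \(\psi=\min\{T_h(y,\cdot),T(x,y)\}\). This function is Lipschitz, is constant outside a compact set, and satisfies \(|\grad\psi|\leq1\). Take \(0<b<1\), and substitute \(g=e^{2b\lambda\psi}u\) in \eqref{eq:weak}. With \(F=e^{b\lambda\psi}u\), this gives
\[
 \|\grad F\|^2+(1-b^2)\lambda^2\|F\|^2\quad\leq\quad A_\lambda .
\]
Sobolev's inequality on a road through \(x\) yields \(F(x)\leq C\lambda\). That is, \(u(x)\leq C\lambda e^{-b\lambda T_h(x,y)}\).

Now \(T_h(x,y)\to T(x,y)\) as \(h\to0\), by the compactness argument used in \citet{Kendall17}. Indeed nearly optimal paths stay in a bounded set, since \(V\) has linear growth. They are therefore uniformly Lipschitz, and any uniform limit is a \(\Pi\)-path because \(V\) is upper semicontinuous. Hence \(\limsup\lambda^{-1}\log u(x)\leq-T(x,y)\).

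\emph{Lower bound.} Take \(\eta\in C_c^\infty\) and \(h>0\), and substitute \(g=\eta^2/(u+h)\) in \eqref{eq:weak}. With \(w=-\lambda^{-1}\log(u+h)\), this gives \(\|\eta\grad w\|^2\leq\|\eta\|^2+2\lambda^{-1}\|\grad\eta\|\,\|\eta\grad w\|\). So
\[
 \|\eta\grad w\|\quad\leq\quad\|\eta\|+2\lambda^{-1}\|\grad\eta\| .
\]
Let \(I\) be a road segment with travel time \(t_I\), and let \(\eta=1\) on \(I\). By the Cauchy--Schwarz inequality, the oscillation of \(w\) on \(I\) is at most
\[
 t_I\,\nu(I)^{-1/2}\big(\|\eta\|+2\lambda^{-1}\|\grad\eta\|\big).
\]
Sum this over a finite chain of road segments from \(x\) to \(y\). Let \(h\to0\), then \(\lambda\to\infty\), and then let each \(\eta\) decrease to the indicator of its segment. We find that \(-\liminf\lambda^{-1}\log u(x)\) is at most the travel time of the chain.

It remains to find chains with travel time close to \(T(x,y)\). By \citet[Theorem 1]{BCK}, almost surely, \(V\) is bounded away from zero on each compact interior portion of each geodesic, and such a portion consists of finitely many road segments. To deal with the end-point \(x\), consider the cell containing \(x\) in the tessellation formed by the roads of class \(j\). For large \(j\) this convex polygon lies within distance \(s_j\) of \(x\), by Lemma \ref{lem:count}(a). Its boundary has travel time at most \(2\pi s_j2^{j/(\gamma-1)}\), which tends to zero if \(\delta\) is small. This boundary meets both the geodesic and a road through \(x\). Treating \(y\) in the same way produces the required chain.
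\end{proof}

The metric \(T\) exists in every dimension \(d\), provided \(\gamma>d\). By contrast, the singular diffusions constructed above have no useful analogue for \(d\geq3\), however the roads are weighted.

\begin{thm}\label{thm:higher}
Let \(d\geq3\). Let \(w>0\) be measurable, with \(\int_0^1w(v)v^{-\gamma}\dd v<\infty\), and form \((\En,\Dom)\) from the line measure \(M=\sum w(v)\delta_\ell\) in \(\Reals^d\). Almost surely the associated diffusion, started on a road, never leaves that road.
\end{thm}
\begin{proof}
By the Slivnyak--Mecke formula, we may suppose that the road is a fixed line \(\ell_0\) added to \(\Pi\). Let \(\eta\in C_c^\infty\), and put \(f_r=\eta\cdot(1-\dist(\cdot,\ell_0)/r)_+\). Only finitely many other roads with \(v>1\) meet \(\supp\eta\), and none of them meets \(\ell_0\). So these contribute nothing to \(\En(f_r,f_r)\) for small \(r\). The contribution of \(\ell_0\) does not depend on \(r\). The mean contribution of the roads with \(v\leq1\) is \(O(r^{-2}r^{d-1})\), which is bounded.

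By Fatou's lemma, \(f_r\) is bounded in \(\Dom\) along some sequence \(r\to0\). Hence \(\eta1_{\ell_0}\) is quasi-continuous, by (D1). Points of \(\ell_0\) have positive capacity. So (D2), applied to a sequence of \(\eta\) increasing to \(1\), shows that \(1_{\ell_0}\) is continuous along paths started from any of them.
\end{proof}

\section{Conclusion}\label{sec:conclusion}

For the Poisson line metric space we have obtained:
\begin{enumerate}
\item a quenched scaling limit for network Brownian motion in the plane, for all \(\gamma>2\) and \(\kappa\geq0\), from every starting point;
\item the complete phase diagram, including the boundary cases;
\item diffusions of Liouville type, with their Dirichlet forms and spectral dimensions;
\item Brownian motions which recover the travel-time metric through Varadhan's formula;
\item an obstruction to such constructions in dimensions three and higher.
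\end{enumerate}

Several questions remain. We have not obtained two-sided heat kernel estimates. Theorem \ref{thm:varadhan} is proved only for points on roads, and one would like a version valid from every starting point. In phase III we have not described the jumps of \(Y\); the value \(\theta<1\) suggests a comparison with stable processes.

In higher dimensions, Theorem \ref{thm:higher} concerns only energies spread evenly along each road. Geodesics do pass from road to road, so an energy weighted by the traffic of geodesics might still yield an irreducible diffusion. It would not be a martingale, and its construction would need other methods.

Finally, the choice \(\kappa=0\) uses nothing but the metric graph \(\Net^\eps\), and always lies in phase I. In this sense the Euclidean structure is the conformal structure of the Poisson line metric space, much as Liouville quantum gravity supplies the conformal structure of the Brownian map. It is natural to ask whether other intrinsically defined random walks on \((\Reals^2,T)\) have the same limit.

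\begin{thebibliography}{99}\small
\bibitem[Agmon(1982)]{Agmon} Agmon, S. (1982). \emph{Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations}. Princeton University Press.
\bibitem[Aldous(2014)]{Aldous} Aldous, D.~J. (2014). Scale-invariant random spatial networks. \emph{Electron. J. Probab.} 19, no.~15.
\bibitem[Barlow et~al.(1989)]{BPY} Barlow, M.~T., J.~Pitman and M.~Yor (1989). On Walsh's Brownian motions. \emph{S\'eminaire de Probabilit\'es} XXIII, 275--293.
\bibitem[Basok et~al.(2025)]{BCLR} Basok, M., D.~Chelkak, B.~Laslier and M.~Russkikh (2025). Harmonic functions on Tutte embeddings and linearized Monge--Amp\`ere equation. arXiv:2511.06587.
\bibitem[Berestycki(2015)]{Berestycki} Berestycki, N. (2015). Diffusion in planar Liouville quantum gravity. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51, 947--964.
\bibitem[Bingham et~al.(1987)]{BGT} Bingham, N.~H., C.~M. Goldie and J.~L. Teugels (1987). \emph{Regular Variation}. Cambridge University Press.
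\bibitem[Blanc(2024)]{Blanc} Blanc, G. (2024). Fractal properties of Aldous--Kendall random metric. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 60.
\bibitem[Blanc et~al.(2024)]{BCK} Blanc, G., N.~Curien and J.~Kahn (2024). Geodesics in planar Poisson roads random metric. arXiv:2407.07887.
\bibitem[Chelkak et~al.(2023)]{CLR} Chelkak, D., B.~Laslier and M.~Russkikh (2023). Dimer model and holomorphic functions on t-embeddings of planar graphs. \emph{Proc. London Math. Soc.} 126, 1656--1739.
\bibitem[Croydon et~al.(2017)]{CHK} Croydon, D.~A., B.~M. Hambly and T.~Kumagai (2017). Time-changes of stochastic processes associated with resistance forms. \emph{Electron. J. Probab.} 22.
\bibitem[Deuschel and Elad~Altman(2025)]{DEA} Deuschel, J.-D. and H.~Elad Altman (2025). Scaling limits of line models in degenerate environment. arXiv:2512.01483.
\bibitem[Fukushima et~al.(2011)]{FOT} Fukushima, M., Y.~Oshima and M.~Takeda (2011). \emph{Dirichlet Forms and Symmetric Markov Processes} (2nd ed.). De Gruyter.
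\bibitem[Garban et~al.(2016)]{GRV} Garban, C., R.~Rhodes and V.~Vargas (2016). Liouville Brownian motion. \emph{Ann. Probab.} 44, 3076--3110.
\bibitem[Grigor'yan and Hu(2014)]{GH} Grigor'yan, A. and J.~Hu (2014). Upper bounds of heat kernels on doubling spaces. \emph{Moscow Math. J.} 14, 505--563.
\bibitem[Hino and Ram\'{\i}rez(2003)]{HR} Hino, M. and J.~A. Ram\'{\i}rez (2003). Small-time Gaussian behavior of symmetric diffusion semigroups. \emph{Ann. Probab.} 31, 1254--1295.
\bibitem[Kahn(2016)]{Kahn} Kahn, J. (2016). Improper Poisson line process as SIRSN in any dimension. \emph{Ann. Probab.} 44, 2694--2725.
\bibitem[Kendall(2017)]{Kendall17} Kendall, W.~S. (2017). From random lines to metric spaces. \emph{Ann. Probab.} 45, 469--517. arXiv:1403.1156.
\bibitem[Kendall(2020)]{Kendall20} Kendall, W.~S. (2020). Rayleigh random flights on the Poisson line SIRSN. \emph{Electron. J. Probab.} 25. arXiv:1908.08481.
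\bibitem[Moser(1961)]{Moser} Moser, J. (1961). On Harnack's theorem for elliptic differential equations. \emph{Comm. Pure Appl. Math.} 14, 577--591.
\bibitem[Muller(1956)]{Muller} Muller, M.~E. (1956). Some continuous Monte Carlo methods for the Dirichlet problem. \emph{Ann. Math. Statist.} 27, 569--589.
\bibitem[von Neumann(1931)]{vN} von Neumann, J. (1931). \"Uber einen Hilfssatz der Variationsrechnung. \emph{Abh. Math. Sem. Univ. Hamburg} 8, 28--31.
\bibitem[Rad\'o(1926)]{Rado} Rad\'o, T. (1926). Geometrische Betrachtungen \"uber zweidimensionale regul\"are Variationsprobleme. \emph{Acta Sci. Math. (Szeged)} 2, 228--253.
\bibitem[Rhodes and Vargas(2014)]{RV} Rhodes, R. and V.~Vargas (2014). Spectral dimension of Liouville quantum gravity. \emph{Ann. Henri Poincar\'e} 15, 2281--2298.
\bibitem[Stone(1963)]{Stone} Stone, C. (1963). Limit theorems for random walks, birth and death processes, and diffusion processes. \emph{Illinois J. Math.} 7, 638--660.
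\bibitem[Varadhan(1967)]{Varadhan} Varadhan, S.~R.~S. (1967). On the behavior of the fundamental solution of the heat equation with variable coefficients. \emph{Comm. Pure Appl. Math.} 20, 431--455.
\end{thebibliography}

\end{document}
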